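\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\JS}{\mathcal Z}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\title[On the possible KMS bundles for periodic flows]{On the possible KMS bundles for periodic flows on a simple nuclear $\mathcal Z$-stable $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

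\begin{document}

\begin{abstract}
Let $A$ be a unital separable simple nuclear $\JS$-stable $C^*$-algebra. We prove that every proper simplex bundle whose fibre over zero is the trace simplex of $A$ is the KMS bundle of a periodic flow on $A$. When $A$ satisfies the UCT we determine all KMS bundles of periodic flows on $A$, including the flows that move traces. Nuclearity cannot be weakened to exactness.
\end{abstract}

\maketitle

\section{Introduction}

Bratteli, Elliott, Herman and Kishimoto showed in \cite{BEH} and \cite{BEK} that the equilibrium states of a flow on a simple unital $C^*$-algebra can depend on the temperature in an almost arbitrary way. In their examples the algebra is built to fit the prescribed equilibrium states, and it is a harder problem to decide what can happen on an algebra given in advance. In \cite{Th} Thomsen found a simple unital AF algebra on which every compact set containing zero is the set of inverse temperatures of a periodic flow.

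Later work prescribes the whole bundle of KMS simplices. Elliott and Thomsen, \cite{ET}, realised every bundle with the correct fibre over zero on every infinite-dimensional simple unital AF algebra. For $\JS$-stable algebras with a unique trace this was done for compact bundles by Elliott, Sato and Thomsen, \cite{EST}, and for all bundles by Elliott and Sato, \cite{ES}. Neagu, \cite{N}, extended another result of \cite{EST} to all unital Kirchberg algebras in the UCT class. He also treated the finite classifiable algebras, under two restrictions: the algebra has real rank zero, and the bundle is compact. The purpose of this paper is to remove both restrictions, as well as the UCT. In the presence of the UCT we also allow the flow to move the traces, and we obtain a necessary and sufficient condition for a bundle to come from a periodic flow.

The flows in the papers just mentioned are dual actions on crossed products by $\Z$. The bundle is encoded in an ordered $K_0$-group, and a non-compact bundle forces one to classify non-simple algebras. As explained in \cite{N}, this is the source of the two restrictions. We encode the bundle in traces instead, and we replace the crossed product by the Toeplitz algebra of a correspondence $X$. By Pimsner's theorem, \cite{Pi}, this does not change the $KK$-class. The use of such Toeplitz algebras to produce simple algebras goes back to Kumjian, \cite{Ku}. By the work of Laca and Neshveyev, \cite{LN}, their KMS states are governed by an inequality $X^*\varphi\le\varphi$. We arrange that at inverse temperature $\beta$ the map $X^*$ multiplies a trace which sits over the point $t\in[0,1]$ by
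$$
1+\Bigl(t-\frac{e^{-\beta}}{1+e^{-\beta}}\Bigr)^2 ,
$$
so that the inequality singles out one fibre. The correspondences are obtained by applying the existence theorem of \cite{CGSTW} to cones, and the UCT is avoided by means of Schafhauser's rigidity theorem, \cite{Sc}.

\section{Statement of results}

All $C^*$-algebras are separable, apart from infinite products, von Neumann algebras and algebras of adjointable operators. We write $T(A)$ for the tracial state space of a unital $C^*$-algebra $A$, and $\JS$ for the Jiang--Su algebra. As in the papers above, KMS states are required to be invariant. Thus the $0$-KMS states of a flow $\theta$ on $A$ are the $\theta$-invariant tracial states. The \emph{KMS bundle} of $\theta$ is the space of pairs $(\omega,\beta)$, where $\omega$ is a $\beta$-KMS state, together with the projection $(\omega,\beta)\mapsto\beta$.

A \emph{proper simplex bundle} $(S,\pi)$ consists of a second countable locally compact Hausdorff space $S$ and a proper continuous map $\pi:S\to\R$ such that
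\begin{itemize}
\item each fibre $\pi^{-1}(\beta)$ is a, possibly empty, Choquet simplex, and
\item the continuous real functions on $S$ which are affine on each fibre separate the points of $S$.
\end{itemize}
An isomorphism is a homeomorphism which respects the projections and is affine on fibres. By properness, continuity in one direction suffices. The KMS bundle of a flow on a unital $C^*$-algebra is always a proper simplex bundle, \cite{ET}.

\begin{thm}\label{main}
Let $A$ be a unital simple nuclear $\JS$-stable $C^*$-algebra, and let $(S,\pi)$ be a proper simplex bundle such that $\pi^{-1}(0)$ is affinely homeomorphic to $T(A)$. There is a $2\pi$-periodic flow on $A$ which fixes every trace and whose KMS bundle is isomorphic to $(S,\pi)$.
\end{thm}

The case $T(A)=\emptyset$ is included. When $\tau\in T(A)$ we can take $S=(T(A)\times\{0\})\cup(\{\tau\}\times K)$, and we get the following.

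\begin{cor}
Let $A$ be as in Theorem \ref{main}, with $T(A)\ne\emptyset$, and let $K\subseteq\R$ be a closed set containing $0$. Then $K$ is the set of inverse temperatures of a $2\pi$-periodic flow on $A$ which has exactly one $\beta$-KMS state for each $\beta\in K\setminus\{0\}$.
\end{cor}

If $K_0(A)$ separates the traces, every flow fixes them, and Theorem \ref{main} describes the KMS bundles of all flows on $A$. In general a flow can move traces. Call a continuous action $\gamma$ of the circle $\T$ on $T(A)$ by affine homeomorphisms \emph{admissible} when $\gamma_z(\tau)$ and $\tau$ agree on $K_0(A)$ for all $z$ and $\tau$. Denote its set of fixed points by $T(A)^\gamma$.

\begin{thm}\label{range}
Let $A$ be a unital simple nuclear $\JS$-stable $C^*$-algebra which satisfies the UCT. A proper simplex bundle $(S,\pi)$ is isomorphic to the KMS bundle of a $2\pi$-periodic flow $\theta$ on $A$ if and only if $\pi^{-1}(0)$ is affinely homeomorphic to $T(A)^\gamma$ for some admissible action $\gamma$. Given such an action, $\theta$ can be chosen such that $\tau\circ\theta_t=\gamma_{e^{it}}(\tau)$ for all $t\in\R$ and $\tau\in T(A)$.
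\end{thm}

The theorem of Elliott and Sato on algebras with a unique trace does not need nuclearity. With more than one trace this changes.

\begin{thm}\label{counter}
There are a unital simple exact $\JS$-stable $C^*$-algebra $A$ and a proper simplex bundle $(S,\pi)$ with $\pi^{-1}(0)=T(A)$ which is not isomorphic to the KMS bundle of any flow on $A$, periodic or not.
\end{thm}

Our treatment of flows that move traces uses the compactness of $\T$, and it leaves the following open.

\begin{q}
Does Theorem \ref{range} hold for arbitrary flows when admissible actions of $\T$ are replaced by admissible actions of $\R$?
\end{q}

\section{Preparatory lemmas}

We use the following results from classification theory. In all three, $A$ and $C$ are unital, simple, nuclear and $\JS$-stable.
\begin{itemize}
\item[(C1)] If $B$ is unital, nuclear and satisfies the UCT, every morphism from the Elliott invariant of $B$ to that of $C$ which takes traces on $C$ to faithful traces on $B$ is induced by a unital embedding $B\to C$; Corollary C in \cite{CGSTW}.
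\item[(C2)] If $A$ and $C$ satisfy the UCT, every isomorphism between their invariants $(K_0,[1],K_1,T,\text{pairing})$ is induced by an isomorphism $A\to C$. This is the unital classification theorem; see \cite{CGSTW} for a proof and for its history.
\item[(C3)] If there is a unital embedding $A\to C$ which is a $KK$-equivalence and induces a bijection $T(C)\to T(A)$, then $A\simeq C$; Theorem A in \cite{Sc}.
\end{itemize}

By a \emph{system} we mean a unital $C^*$-algebra $B$ with a continuous action $\alpha$ of $\T$, which is the same as a $2\pi$-periodic flow. When no action is specified it is the trivial one, and tensor products carry the diagonal action. An element $a$ has \emph{degree} $n$ when $\alpha_z(a)=z^na$. Let $T_\beta(B)$ be the set of states $\varphi$ such that
\begin{equation}\label{kms}
\varphi(ab)=e^{-\beta n}\varphi(ba)
\end{equation}
whenever $a$ has degree $n$ and $b\in B$. For $\beta\neq0$ these are the $\beta$-KMS states, while $T_0(B)=T(B)$ consists of all tracial states, invariant or not. The functor $T_\beta$ takes inductive limits to inverse limits. Furthermore,
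\begin{equation}\label{product}
T_\beta(D)=\{\omega\}\quad\Longrightarrow\quad T_\beta(B\otimes D)=\{\varphi\otimes\omega:\ \varphi\in T_\beta(B)\},
\end{equation}
because $d\mapsto\psi(b\otimes d)$ is positive and satisfies \eqref{kms} when $\psi\in T_\beta(B\otimes D)$ and $b\ge0$.

Let $\chi_n$ be the one-dimensional representation $z\mapsto z^n$. For $V=\chi_{n_1}\oplus\dots\oplus\chi_{n_k}$ the set $T_\beta(\End V)$ consists of the Gibbs state $\tr_\beta$ alone. It gives the $j$'th summand the weight $e^{-\beta n_j}/Z_\beta(V)$, where $Z_\beta(V)=\sum_je^{-\beta n_j}$. For a system $B$ we set
$$
\widehat B=\{f\in C([0,1],B):\ f(0)\in\C1\}.
$$
This algebra is homotopy equivalent to $\C$.

Let $B$ and $C$ be systems. A \emph{$B$--$C$ correspondence} is a countably generated $\T$-equivariant Hilbert $C$-module $Y$ with an equivariant unital $*$-homomorphism $B\to\mathcal L(Y)$. We write $\Theta_{\xi,\eta}$ for the operator $\zeta\mapsto\xi\ip\eta\zeta$. By the equivariant stabilisation theorem $Y$ has a \emph{frame}, by which we mean a sequence of vectors $\xi_i$, of degrees $n_i$, such that $\sum_i\Theta_{\xi_i,\xi_i}=1$ strictly. Following \cite{LN}, for $\varphi\in\R^+T_\beta(C)$ we set
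$$
\Tr_\varphi(y)=\sum_ie^{-\beta n_i}\varphi(\ip{\xi_i}{y\xi_i}),\qquad y\in\mathcal L(Y).
$$
We only consider correspondences for which $\Tr_\varphi(1)$ is always finite. If $x\in\mathcal L(Y_1,Y_2)$ has degree $n$ and $y\in\mathcal L(Y_2,Y_1)$, then
\begin{equation}\label{cyclic}
\Tr_\varphi(xy)=e^{-\beta n}\Tr_\varphi(yx).
\end{equation}
To see this, expand in frames of $Y_1$ and $Y_2$ and apply \eqref{kms} to each term; the double sum converges absolutely by the Cauchy--Schwarz inequality. In particular $\Tr_\varphi$ does not depend on the frame, and it defines an element $Y^*\varphi$ of $\R^+T_\beta(B)$. Since tensor products of frames are frames, we have
$$
(Y_1\otimes_CY_2)^*\varphi=Y_1^*(Y_2^*\varphi),\qquad (Y_1\otimes Y_2)^*(\varphi_1\otimes\varphi_2)=Y_1^*\varphi_1\otimes Y_2^*\varphi_2
$$
for interior and exterior tensor products, respectively. By the first identity, equivariantly Morita equivalent systems have isomorphic cones $\R^+T_\beta$.

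The Toeplitz algebra $\mathcal T_X$ of a $B$--$B$ correspondence $X$ is generated by $B$ and the creation operators $\ell_\xi$ on the Fock module $\bigoplus_{k\ge0}X^{\otimes k}$. It is a system, in which $\ell_\xi$ has the degree of $\xi$. The inequality in the next lemma, and the construction of states from it, are due to Laca and Neshveyev, \cite{LN}. More general results on simplicity and on KMS states can be found in \cite{MS}, but our case has a short direct proof.

\begin{lemma}\label{toeplitz}
Let $B$ be a nuclear system and $Y$ a $B$--$B$ correspondence such that
\begin{itemize}
\item[a)] no non-zero element of $B$ acts as a compact operator on $Y$, and
\item[b)] $\ip Y{JY}$ generates $B$ as an ideal for each non-zero ideal $J$ in $B$.
\end{itemize}
Set $X=Y\oplus Y$. Then $\mathcal T_X$ is simple and nuclear, the inclusion $B\subseteq\mathcal T_X$ is a $KK$-equivalence, and for each $\beta\in\R$ restriction is a bijection from $T_\beta(\mathcal T_X)$ onto $\{\varphi\in T_\beta(B):\ X^*\varphi\le\varphi\}$.
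\end{lemma}

\begin{proof}
Nuclearity is Theorem 4.6.25 in \cite{BO}, and the $KK$-equivalence is Theorem 4.4 in \cite{Pi}. Write $X^{\otimes k}=\bigoplus_wX_w$, where $w$ runs through the words of length $k$ in the letters $1,2$, and $X_w\simeq Y^{\otimes k}$. Let $Q_k$ be the projection of the Fock module onto $X^{\otimes k}$.

We first prove simplicity. For $x\in\mathcal T_X$ the operator $Q_{k+1}xQ_{k+1}-(Q_kxQ_k)\otimes1$ on $X^{\otimes(k+1)}$ is compact, as one checks for $x=\ell_\xi\ell_\eta^*$. If $y\in\mathcal L(X^{\otimes k})$ and $y\otimes1$ is compact, every $\ip\xi{y\eta}$ acts compactly on $X$, so that $y=0$ by a). Thus $y\mapsto y\otimes1$ is isometric modulo the compact operators, and $\|Q_kxQ_k\|$ is non-decreasing in $k$. A non-zero ideal $I$ in $\mathcal T_X$ therefore contains a positive element $x$ with $\|Q_kxQ_k\|\ge1$ for all large $k$. Choose a self-adjoint finite sum $x_0$ of operators $\ell_\xi\ell_\eta^*$ with $\|x-x_0\|<1/4$. Choose $m$ larger than the length of all tensors in this sum and such that $\|Q_mxQ_m\|\ge1$. There is a unit vector $\xi\in X^{\otimes m}$ such that $b=\ip\xi{x_0\xi}$ has norm greater than $1/2$. The element $\ell_\xi^*x_0\ell_\xi-b$ is a sum of terms $\ell_\zeta$ and $\ell_\zeta^*$ with $\zeta\in X^{\otimes k}$, $1\le k\le m$. Let $w=1\cdots12$ have length $m+1$. Since $B$ acts faithfully on $X_w$ there is a unit vector $\eta\in X_w$ with $\|\ip\eta{b\eta}\|>1/2$. Comparing letters in position $m+1$ we see that $\ell_\eta^*\ell_\zeta\ell_\eta=0$ for all the above $\zeta$. Hence $\ip\eta{b\eta}=\ell_\eta^*\ell_\xi^*x_0\ell_\xi\ell_\eta$ is within $1/4$ of $I$. So the quotient map is not isometric on $B$, which means that $I\cap B\ne0$. Then $1\in I$ by b).

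Next let $\omega\in T_\beta(\mathcal T_X)$ and $\varphi=\omega|_B$. We work in the GNS representation of $\omega$. For a frame $(\xi_i)$ of $X_w$, the sum $P_w=\sum_i\ell_{\xi_i}\ell_{\xi_i}^*$ converges strongly to the projection onto the closed span of the ranges of $\ell_\xi$, $\xi\in X_w$. It commutes with $B$, and since its terms have degree $0$ we have $\omega(P_wy)=\omega(yP_w)$ for $y\in\mathcal T_X$. By \eqref{kms}, $\omega(P_wb)=X_w^*\varphi(b)$ for $b\in B$. Projections belonging to different words of the same length are orthogonal. It follows that $X^*\varphi\le\varphi$. Since $\omega(P_w)$ depends only on the length $k$ of $w$, it also follows that $\omega(P_w)\le2^{-k}$. If $k\geq 1$ and $\xi\in X_w$, then $\ell_\xi P_v=P_{wv}\ell_\xi$ for all words $v$, and therefore
$$
\omega(\ell_\xi)=\omega(P_w\ell_\xi)=\omega(\ell_\xi P_w)=\omega(P_{ww}\ell_\xi)=\omega(P_{www}\ell_\xi)=\cdots .
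$$
The Cauchy--Schwarz inequality now gives $\omega(\ell_\xi)=0$. For $\xi\in X^{\otimes k}$ of degree $n$ and $\eta\in X^{\otimes l}$, the number $\omega(\ell_\xi\ell_\eta^*)=e^{-\beta n}\omega(\ell_\eta^*\ell_\xi)$ is thus $0$ when $k\ne l$ and $e^{-\beta n}\varphi(\ip\eta\xi)$ when $k=l$. Hence $\varphi$ determines $\omega$.

Finally, let $\varphi\in T_\beta(B)$ satisfy $X^*\varphi\le\varphi$. For $0<c<1$ set $\psi=\varphi-cX^*\varphi\ge0$. Then $\sum_kc^k(X^*)^k\psi=\varphi$, so
$$
\omega_c(y)=\sum_{k\ge0}c^k\Tr_\psi(Q_kyQ_k)
$$
is a state on $\mathcal T_X$ extending $\varphi$. By \eqref{cyclic}, $\omega_c(by)=e^{-\beta n}\omega_c(yb)$ and $\omega_c(\ell_\xi y)=ce^{-\beta n}\omega_c(y\ell_\xi)$ when $b\in B$ and $\xi\in X$ have degree $n$. A weak* limit point for $c\to1$ satisfies \eqref{kms} for $a=b$ and $a=\ell_\xi$, hence for their adjoints and for all products of such elements. It therefore lies in $T_\beta(\mathcal T_X)$.
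\end{proof}

In the next two lemmas all actions are trivial.

\begin{lemma}\label{exist}
Let $B$ be unital and nuclear, and let $C$ be unital, simple, nuclear and $\JS$-stable with $T(C)\neq\emptyset$. Let $L:T(C)\to\R^+T(B)$ be a continuous affine map such that $L\tau$ is faithful for all $\tau$. There is a $B$--$C$ correspondence $Y$ such that $Y^*\tau=L\tau$ for all $\tau\in T(C)$, and no non-zero element of $B$ acts compactly on $Y$.
\end{lemma}

\begin{proof}
Since we can take direct sums, we may assume that $L\tau(1)\le1$ for all $\tau$. The algebra $\widehat B$ is nuclear and satisfies the UCT, with $K_0=\Z[1]$ and $K_1=0$. By (C1) there is a unital embedding $\rho:\widehat B\to C$ such that
$$
\tau(\rho(f))=\int_0^1L\tau(f(t))\dd t+(1-L\tau(1))f(0),\qquad\tau\in T(C).
$$
Let $Y$ be the closed right ideal generated by $\rho(C_0((0,1],B))$, with the left action $b\cdot\rho(f)c=\rho(bf)c$. Choose non-negative $g_i\in C_0((0,1])$ with $\sum_ig_i^2=1$ on $(0,1]$. Then $(\rho(g_i))$ is a frame, and $Y^*\tau(b)=\sum_i\tau(\rho(g_i^2b))=L\tau(b)$. If $b$ acts compactly, $\sum_i\rho(g_i^2b)$ converges in norm. As $\rho$ is isometric, this forces $b=0$.
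\end{proof}

We shall use Lazar's theorem, \cite{La}, that a non-empty closed face of a metrizable Choquet simplex is the range of a continuous affine retraction.

\begin{lemma}\label{enlarge}
Let $A$ be unital, simple, nuclear and $\JS$-stable, and assume that $T(A)$ is a non-empty closed face of a metrizable Choquet simplex $\Delta$. There are a unital simple nuclear $\JS$-stable $C^*$-algebra $C$, a unital inclusion $A\subseteq C$ which is a $KK$-equivalence, and continuous affine maps $\iota:\Delta\to T(C)$ and $\kappa:T(C)\to\Delta$ such that $\kappa\circ\iota=\id$ and $\iota(s)|_A=s$ for $s\in T(A)$.
\end{lemma}

\begin{proof}
Let $r:\Delta\to T(A)$ be a continuous affine retraction. By \cite{Bl} there is a simple unital AF algebra with trace simplex $\Delta$. Let $E$ be its tensor product with $\JS$. Lemma \ref{exist} gives an $A$--$E$ correspondence $H$ with $H^*s=r(s)$ for $s\in\Delta=T(E)$. Then $\Tr_s$ is a faithful tracial state on $\mathcal L(H)$. The function $s\mapsto\Tr_s(y)$ is continuous and affine for $y\in A+\mathcal K(H)$, since $\Tr_s(\Theta_{\xi,\eta})=s(\ip\eta\xi)$. Set
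$$
B=A+C_0((0,1],\mathcal K(H))\subseteq C([0,1],\mathcal L(H)).
$$
This algebra is nuclear, and $A\subseteq B$ is a homotopy equivalence. Define $\iota',\lambda:\Delta\to T(B)$ by
$$
\iota'(s)=\Tr_s\circ\ev_1,\qquad\lambda(s)=\int_0^1\Tr_s\circ\ev_t\dd t .
$$
Both traces restrict to $r(s)$ on $A$, and $\lambda(s)$ is faithful.

We construct a left inverse of $\iota'$. As $E$ is simple and unital, there are $\eta_1,\dots,\eta_m\in H$ with $\sum_k\ip{\eta_k}{\eta_k}=1$. Each $\tau\in T(B)$ defines a trace $\tau'$ of norm at most $1$ on $\mathcal K(H)$ by $\tau'(y)=\tau(t\mapsto ty)$. Set $\sigma_\tau(e)=\sum_k\tau'(\Theta_{\eta_ke,\eta_k})$ for $e\in E$. The trace property of $\tau'$ gives $\sigma_\tau(\ip\xi\xi)=\tau'(\Theta_{\xi,\xi})$. Taking $\xi=\eta_ke$ and summing over $k$ we see that $\sigma_\tau$ is a positive trace. Summing over a frame we see that $\sigma_\tau(1)=\Tr_{\sigma_\tau}(1)\le1$. For $\tau=\iota'(s)$ we have $\sigma_\tau=s$. So for a fixed $s_0\in\Delta$ the formula $\kappa'(\tau)=\sigma_\tau+(1-\sigma_\tau(1))s_0$ defines a continuous affine map $T(B)\to\Delta$ with $\kappa'\circ\iota'=\id$.

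It remains to make $B$ simple. Lemma \ref{exist} gives a $B$--$A$ correspondence $Y_0$ with $Y_0^*\tau=\frac14\lambda(\tau)$ for $\tau\in T(A)$. Set $Y=Y_0\otimes_AB$. Condition a) of Lemma \ref{toeplitz} holds because $Y\otimes_{\ev_0}A\simeq Y_0$. Condition b) holds because $B$ acts faithfully on $Y_0$ and $A$ is simple. Set $X=Y\oplus Y$ and $C=\mathcal T_X\otimes\JS$. Restriction identifies $T(C)$ with
$$
\{\tau\in T(B):\ \tfrac12\lambda(\tau|_A)\le\tau\}.
$$
The map $\Phi(\tau)=\frac12(\tau+\lambda(\tau|_A))$ is an affine homeomorphism of $T(B)$ onto this set, with inverse $\tau\mapsto2\tau-\lambda(\tau|_A)$, and it preserves restrictions to $A$. Take $\iota=\Phi\circ\iota'$ and $\kappa=\kappa'\circ\Phi^{-1}$.
\end{proof}

We need two auxiliary systems. Both come from the following lemma, whose proof is the construction of Jiang and Su, \cite{JS}, with representations of $\T$ in place of integers. A state on $\widehat B$ defines a measure on $[0,1]$ by restriction to the central subalgebra $C[0,1]$. We call this its \emph{central measure}.

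\begin{lemma}\label{js}
Let $V$ be a finite-dimensional representation of $\T$ and let $\epsilon>0$. There is a system $D$, isomorphic to $\JS$ as a $C^*$-algebra, such that $T_\beta(D)$ is a single state $\omega_\beta$ for every $\beta\in\R$. It admits an equivariant unital embedding $\widehat{\End V}\to D$ for which the central measure $m_\beta$ of $\omega_\beta$ satisfies $m_\beta(\{0\})=0$ and $m_\beta(\{1\})\ge1-\epsilon$ for all $\beta$.
\end{lemma}

\begin{proof}
Let $P$ and $Q$ be representations of relatively prime dimensions, both containing $\chi_0$. Let $I(P,Q)$ be the system of $f\in C([0,1],\End(P\otimes Q))$ with $f(0)\in\End P\otimes1$ and $f(1)\in1\otimes\End Q$. An extreme point of $T_\beta(I(P,Q))$ is multiplicative on the centre and hence factors through a point evaluation. So $T_\beta(I(P,Q))$ consists of the states $f\mapsto\int\tr_\beta(f(t))\dd m(t)$, where $m$ is a probability measure on $[0,1]$.

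Fix an integer $b\ge\max\{4,2/\epsilon\}$ and a point $s\in(0,1)$. Set $d=1+b\dim Q$ and
$$
P'=P\otimes(\chi_0\oplus Q^{\oplus b}),\qquad Q'=Q\otimes(\chi_0\oplus P^{\oplus d}).
$$
These again contain $\chi_0$ and have relatively prime dimensions. For $f\in I(P,Q)$ consider the operator
$$
f(t)\oplus\bigl(f(st)\otimes1_{P^{\oplus d}}\bigr)\oplus\bigl(f(s+t-st)\otimes1_{Q^{\oplus b}}\bigr)\oplus\bigl(f(s)\otimes1_{Q^{\oplus b}\otimes P^{\oplus d}}\bigr)
$$
on $P'\otimes Q'$. Write $f(0)=f_0\otimes1$ and $f(1)=1\otimes f_1$. Up to equivariant unitaries which do not depend on $f$, this operator is $(f_0\oplus f(s)^{\oplus b})\otimes1_{Q'}$ when $t=0$, and $1_{P'}\otimes(f_1\oplus f(s)^{\oplus d})$ when $t=1$. The group of equivariant unitaries is connected. Conjugating by a path in it we obtain an equivariant unital embedding $I(P,Q)\to I(P',Q')$.

The induced map on measures is a convex combination of the push-forwards along the four paths, with weights proportional to $1$, $dZ_\beta(P)$, $bZ_\beta(Q)$ and $bdZ_\beta(P)Z_\beta(Q)$. Since $Z_\beta(P),Z_\beta(Q)\ge1$, the constant path has weight at least $1-2/b$. The map therefore multiplies norm distances by at most $1/2$. It also multiplies the mass of $\{0,1\}$ by at most $1/2$, since all four paths take $(0,1)$ into $(0,1)$.

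Tensoring $V$ by a character we may assume that it contains $\chi_0$. Start with $P=V$ and with $Q$ trivial of dimension $\dim V+1$, and iterate, using a dense sequence $s_1=1/2,s_2,\dots$ in $(0,1)$. Let $D$ be the limit. Each $T_\beta(D)$ is a single point, and the corresponding measure for the first algebra has no mass on $\{0,1\}$ and mass at least $1-\epsilon$ at $1/2$. A non-zero element of the $n$'th algebra is non-zero at some $s_k$ with $k\ge n$. Because of the summand $f(t)$, so is its image in the $k$'th algebra, and its image in the next algebra vanishes nowhere. Thus $D$ is simple, and $D\simeq\JS$ by Theorem 6.2 in \cite{JS}. Embed $\widehat{\End V}$ in the first algebra by sending $f$ to $t\mapsto f(\min\{1,2-2t\})\otimes1$.
\end{proof}

As in \cite{BEH} and \cite{Th} we parametrise inverse temperatures by
$$
t_\beta=\frac{e^{-\beta}}{1+e^{-\beta}}\in(0,1).
$$

\begin{cor}\label{gadget}
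There is a system $D\simeq\JS$ with $T_\beta(D)=\{\omega_\beta\}$ for all $\beta$, and there are $D$--$D$ correspondences $G_0$ and $G_1$ such that $G_0^*\omega_\beta=(1-t_\beta)\omega_\beta$ and $G_1^*\omega_\beta=t_\beta\omega_\beta$ for all $\beta$.
\end{cor}

\begin{proof}
Let $D_1$ be given by Lemma \ref{js} for $V=\chi_0\oplus\chi_1$, and let $e_i\in\End V$ be the projection onto $\chi_i$. Let $H_i$ be the closed right ideal in $D_1$ generated by $C_0((0,1])e_i$. With $(g_k)$ as in the proof of Lemma \ref{exist}, $(g_ke_i)_k$ is a frame of $H_i$ of degree $0$. For the state in $T_\beta(D_1)$ we therefore get $\Tr(1_{H_i})=m_\beta((0,1])\tr_\beta(e_i)$, which is $1-t_\beta$ for $i=0$ and $t_\beta$ for $i=1$. Set $D=D_1^{\otimes\infty}$; by \eqref{product} each $T_\beta(D)$ is a point. The exterior product $G_i=H_i\otimes D$ is a $D$--$(D_1\otimes D)$ correspondence, and $D_1\otimes D\simeq D$ as systems.
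\end{proof}

The second auxiliary system serves to move traces. It is an inductive limit in the style of Goodearl, \cite{Go}.

\begin{lemma}\label{rotor}
There is a simple nuclear system $(R,\alpha)$ such that
\begin{itemize}
\item the unital map $\C\to R$ is a $KK$-equivalence,
\item $T_\beta(R)$ is a single state $\rho_\beta$ for each $\beta\ne0$, and
\item the extreme points of $T(R)$ form a circle $\{\varepsilon_w:\ w\in\T\}$, with $\varepsilon_w\circ\alpha_z=\varepsilon_{zw}$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $V_m=\chi_1\oplus\dots\oplus\chi_m$, and let $v_m\in\End V_m$ be the truncated shift, which has degree $1$. Let $N_n\subseteq\prod_{m\ge n}\End V_m$ be generated by $1$, $v=(v_m)$ and $\bigoplus_{m\ge n}\End V_m$. The fixed point algebra of $C^*(1,v)$ is commutative, so $C^*(1,v)$ is nuclear by Theorem 4.5.2 in \cite{BO}, and hence so is $N_n$. We have $N_n=\End V_n\oplus N_{n+1}$. We write $a=(a_n,a')$ accordingly, and regard $T(N_{n+1})$ as a subset of $T(N_n)$.

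The projections $v^k(1-vv^*)v^{*k}$ are orthogonal, and they are equivalent modulo the direct sum. So $v$ is unitary in the GNS representation of any trace in $\bigcap_nT(N_n)$. Conversely, approximate eigenvectors of $v_m$ give, for each $w\in\T$, a character in this intersection which sends $v$ to $w$. Thus $\bigcap_nT(N_n)$ is the simplex of probability measures on $\T$, and $\T$ acts on it by rotation.

Fix $n$, set $M=2^n$, and choose $l\in\mathbb N$ with $2\cosh(l/n)\ge M^2$. For $1\le j\le M$ let $h_j:[0,1]\to[-1,1]$ be $-1$ on $[0,\frac{j-1}M]$, $1$ on $[\frac jM,1]$, and linear in between. Define equivariant unital $*$-homomorphisms $\Lambda_0,\dots,\Lambda_M:\widehat N_n\to\widehat N_{n+1}\otimes\End V_n$ by $\Lambda_0(f)=1\otimes f(1)_n$ and
$$
\Lambda_j(f)(t)=\begin{cases}1\otimes f(-h_j(t))_n,&h_j(t)\le0,\\ f(h_j(t))'\otimes1,&h_j(t)\ge0.\end{cases}
$$
With $W=\chi_0^{\oplus M}\oplus\chi_l\oplus\chi_{-l}$, set
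$$
\Lambda=\Lambda_1\oplus\dots\oplus\Lambda_M\oplus\Lambda_0\oplus\Lambda_0:\ \widehat N_n\to\widehat N_{n+1}\otimes\End(V_n\otimes W).
$$
Let $D_n$ be given by Lemma \ref{js} for $V=V_n\otimes W$ and $\epsilon=1/M$. For $f\in\widehat N_n$ put $f_u(t)=f(ut)$. The function $u\mapsto\Lambda(f_u)$ belongs to $\widehat N_{n+1}\otimes\widehat{\End V}$, so we get an equivariant unital $*$-homomorphism $\psi_n:\widehat N_n\to\widehat N_{n+1}\otimes D_n$. Let $R$ be the limit of the systems $\widehat N_n\otimes D_{n-1}\otimes\dots\otimes D_1$ under the maps $\psi_n\otimes\id$. It is nuclear and satisfies the UCT, with $K_0=\Z[1]$ and $K_1=0$. This gives the first item.

A proper ideal in $R$ is determined by proper ideals $J_n\subseteq\widehat N_n$ such that $\psi_n(J_n)\subseteq J_{n+1}\otimes D_n$. For $f\in J_n$ and $u\in[0,1]$, all $\Lambda_j(f_u)$ then have entries in $J_{n+1}$. Taking $j=0$ we find that $f(u)_n=0$. Thus for every $n$ the $n$'th coordinate vanishes on $J_n$. Since $\Lambda_1(f)$ takes all the values $f(u)'\otimes1$, induction on $k$ shows that for every $n$ the $(n+k)$'th coordinate vanishes on $J_n$. So $J_n=0$, and $R$ is simple.

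By \eqref{product}, $T_\beta(R)$ is the inverse limit of the non-empty sets $T_\beta(\widehat N_n)$ under the norm contractions $\Psi_n(\varphi)=(\varphi\otimes\omega_\beta)\circ\psi_n$. By the choice of $D_n$, the state $\Psi_n(\varphi)$ is a convex combination in which $(\varphi\otimes\tr_\beta)\circ\Lambda$ has weight at least $1-1/M$. If $|\beta|\ge1/n$, the blocks $\Lambda_1,\dots,\Lambda_M$ have total weight $M/(M+2\cosh l\beta)\le1/M$ in the latter state. Then $\Psi_n(\varphi)$ is within $4/M$ of a state which does not depend on $\varphi$. This gives the second item.

Now let $\beta=0$, so that all $M+2$ blocks have the same weight. For $\sigma\in T(N_n)$ write $\sigma^{(n)}=\sigma\circ\ev_1\in T(\widehat N_n)$; this map is isometric. The sets $\{|h_j|<1\}$ are disjoint, so the central measure of $\Psi_n(\varphi)$ has mass at least $1-2/M$ at $1$. Moreover $\Lambda_j(f)(1)=f(1)'\otimes1$ for $j\geq 1$. Hence
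\begin{itemize}
\item[i)] every $\Psi_n(\varphi)$ is within $4\cdot2^{-n}$ of $\sigma^{(n)}$ for some $\sigma\in T(N_n)$, and
\item[ii)] $\|\Psi_n(\sigma^{(n+1)})-\sigma^{(n)}\|\le6\cdot2^{-n}$ for $\sigma\in T(N_{n+1})$.
\end{itemize}
For $\sigma\in\bigcap_nT(N_n)$ it follows from ii) that $\varphi_n=\lim_m\Psi_n\cdots\Psi_{m-1}(\sigma^{(m)})$ exists in norm, uniformly in $\sigma$, and that $\|\varphi_n-\sigma^{(n)}\|\to0$. So $\sigma\mapsto(\varphi_n)$ is a continuous, affine and equivariant injection into $T(R)$. Conversely, let $(\varphi_n)\in T(R)$. Use i) to choose $\sigma_n\in T(N_n)$ with $\|\varphi_n-\sigma_n^{(n)}\|\le4\cdot2^{-n}$. By ii), $\|\sigma_n-\sigma_{n+1}\|\le12\cdot2^{-n}$. The limit $\sigma$ lies in $\bigcap_nT(N_n)$, and $(\varphi_n)$ is its image. This gives the third item.
\end{proof}

The last lemma places a bundle inside a single simplex. It is a variant of the interpolation lemmas in Section 2 of \cite{BEK}. Let $(S,\pi)$ be a proper simplex bundle and set $p(s)=t_{\pi(s)}$. Add to $S$ one point over $0$ and one point over $1$, whose basic neighbourhoods are the inverse images under $p$ of neighbourhoods of $0$ and $1$. The result is a compact metrizable space $\overline S$ with a continuous map $p:\overline S\to[0,1]$. Let $\mathcal A$ be the order unit space of continuous real functions on $\overline S$ that are affine on the fibres of $p$, and let $\Delta(S)$ be its state space. Then $\mathcal A=\Aff\Delta(S)$. Since $\mathcal A$ separates points, we can regard $S$ as a subspace of $\Delta(S)$. For $s\in\Delta(S)$ and $g\ge0$ in $C[0,1]$, define $gs\in\R^+\Delta(S)$ and a probability measure $\mu_s$ on $[0,1]$ by
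$$
(gs)(f)=s((g\circ p)f),\qquad\int g\dd\mu_s=s(g\circ p).
$$

\begin{lemma}\label{bundle}
$\Delta(S)$ is a metrizable Choquet simplex, and $\pi^{-1}(\beta)$ is the closed face $\{s\in\Delta(S):\ \mu_s=\delta_{t_\beta}\}$.
\end{lemma}

\begin{proof}
The space $\mathcal A$ is separable. To see that $\Delta(S)$ is a simplex it suffices, by Section II.3 in \cite{Al}, to interpolate strictly between functions $f_1,f_2<g_1,g_2$ in $\mathcal A$. This can be done on each fibre $p^{-1}(t)$, since the fibre is a simplex. The restrictions of the elements of $\mathcal A$ contain the constants and separate points, so they are dense in $\Aff p^{-1}(t)$. Hence some $h_t\in\mathcal A$ interpolates strictly on $p^{-1}(t)$. By compactness it does so over a neighbourhood of $t$. Patch the functions $h_t$ together by a partition of unity on $[0,1]$.

Every $s\in\Delta(S)$ is given by a probability measure on $\overline S$, whose image under $p$ is $\mu_s$. If $\mu_s=\delta_{t_\beta}$, this measure is concentrated on $\pi^{-1}(\beta)$, and $s$ is its barycentre in that fibre. The other inclusion is clear.
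\end{proof}

\section{Proof of the main results when there is a trace}\label{finite}

A periodic flow $\theta$ on $A$ induces an admissible action on $T(A)$, because each $\theta_t$ is homotopic to the identity. The condition in Theorem \ref{range} is therefore necessary.

In this section $A$ is unital, simple, nuclear and $\JS$-stable with $T(A)\ne\emptyset$, and $\gamma$ is an admissible action. We fix a proper simplex bundle $(S,\pi)$ and an identification $\pi^{-1}(0)=T(A)^\gamma$. For Theorem \ref{main} we take $\gamma$ to be trivial. Integrals over $\T$ are taken with respect to the Haar probability measure.

We first enlarge the fibre over $0$ to all of $T(A)$. Let $r:\Delta(S)\to\pi^{-1}(0)$ be a continuous affine retraction, and set
$$
S'=\{(s,r(s)):\ s\in S\}\cup\Bigl\{\Bigl(\int\gamma_z\tau\dd z,\ \tau\Bigr):\ \tau\in T(A)\Bigr\}\subseteq S\times T(A).
$$
This is a proper simplex bundle containing a copy of $S$. Its fibre $S'_\beta$ is $\pi^{-1}(\beta)$ for $\beta\ne0$, while $S'_0=T(A)$. Acting in the second coordinate we extend $\gamma$ to $S'$, and the set of fixed points is $S$. The action extends further to a continuous affine action on $\Delta=\Delta(S')$, which commutes with the maps $s\mapsto gs$.

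By Lemma \ref{bundle}, $T(A)$ is a closed face of $\Delta$. Let $C$, $\iota$ and $\kappa$ be given by Lemma \ref{enlarge}, and let $D$ and $R$ be the systems from Corollary \ref{gadget} and Lemma \ref{rotor}. Set
$$
B=C\otimes R\otimes D .
$$
This is a simple nuclear system, and $A\subseteq B$ is a $KK$-equivalence.

Set $\Delta_0=\Delta$, and let $\Delta_\beta=\Delta^\gamma$ for $\beta\ne0$. Note that $S'_\beta\subseteq\Delta_\beta$ for all $\beta$. We define continuous affine maps $\iota_\beta:\Delta_\beta\to T_\beta(B)$ and $\kappa_\beta:T_\beta(B)\to\Delta_\beta$. For $\beta\ne0$ we use \eqref{product} and set
$$
\iota_\beta(s)=\iota(s)\otimes\rho_\beta\otimes\omega_\beta,\qquad\kappa_\beta(\tau\otimes\rho_\beta\otimes\omega_\beta)=\int\gamma_z\kappa(\tau)\dd z .
$$
For $\beta=0$ we set
$$
\iota_0(s)=\int\iota(\gamma_w^{-1}s)\otimes\varepsilon_w\otimes\omega_0\dd w,\qquad\kappa_0(\tau\otimes\varepsilon_w\otimes\omega_0)=\gamma_w\kappa(\tau).
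$$
The last formula does determine a continuous affine map on $T(B)$. Indeed, the traces $\tau\otimes\varepsilon_w\otimes\omega_0$ form a compact set $\Pi$ which contains the extreme points of $T(B)$. For $f\in\Aff\Delta$ the function $f(\gamma_w\kappa(\tau))$ is continuous on $\Pi$ and affine in $\tau$. A partition of unity on $\T$ shows that it is a uniform limit on $\Pi$ of evaluations at elements of $B$, and these evaluations then converge uniformly on $T(B)$.

For every $\beta$ we have $\kappa_\beta\circ\iota_\beta=\id$. Moreover, with $\alpha$ the action on $B$,
\begin{equation}\label{equiv}
\iota_0(s)\circ\alpha_z=\iota_0(\gamma_zs).
\end{equation}
We extend $\iota$ and $\iota_\beta$ to the cones by homogeneity.

\begin{lemma}\label{key}
There is a $B$--$B$ correspondence $Y$ satisfying a) and b) of Lemma \ref{toeplitz} such that, with $X=Y\oplus Y$ and $g_\beta(t)=1+(t-t_\beta)^2$,
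$$
X^*\varphi=\iota_\beta\bigl(g_\beta\,\kappa_\beta(\varphi)\bigr)
$$
for all $\beta\in\R$ and $\varphi\in T_\beta(B)$.
\end{lemma}

\begin{proof}
For $i,j\in\{0,1\}$ set $g_{ij}(t)=1+(t-i)(t-j)$. These functions are at least $3/4$ on $[0,1]$. With $y_0=1-t_\beta$ and $y_1=t_\beta$ we have
\begin{equation}\label{square}
\sum_{i,j}y_iy_jg_{ij}=g_\beta .
\end{equation}
For $\tau\in T(C)$ define a trace on $C(\T,C)$ by
$$
L_{ij}\tau(f)=\frac12\int\iota\bigl(g_{ij}\gamma_z\kappa(\tau)\bigr)(f(z))\dd z .
$$
It is faithful because $C$ is simple, and it depends continuously and affinely on $\tau$. Let $Y_{ij}$ be the $C(\T,C)$--$C$ correspondence, with trivial action, which Lemma \ref{exist} associates to $L_{ij}$. Define an equivariant unital $*$-homomorphism $\delta:C\otimes R\to C(\T,C)\otimes R$ by $\delta(c\otimes x)(z)=c\otimes\alpha_z^{-1}(x)$. Through $\delta\otimes\id_D$ the exterior product
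$$
Y'_{ij}=Y_{ij}\otimes R\otimes(G_i\otimes_DG_j)
$$
becomes a $B$--$B$ correspondence. For $\tau\in T(C)$ and $\rho\in T_\beta(R)$ we find that
$$
(Y'_{ij})^*(\tau\otimes\rho\otimes\omega_\beta)=\frac{y_iy_j}2\int\iota\bigl(g_{ij}\gamma_z\kappa(\tau)\bigr)\otimes(\rho\circ\alpha_z^{-1})\otimes\omega_\beta\dd z .
$$
We claim that
\begin{equation}\label{piece}
(Y'_{ij})^*\varphi=\frac{y_iy_j}2\,\iota_\beta\bigl(g_{ij}\kappa_\beta(\varphi)\bigr),\qquad\varphi\in T_\beta(B).
\end{equation}
For $\beta\ne0$ this follows from the invariance of $\rho_\beta$. For $\beta=0$ and $\rho=\varepsilon_w$ we have $\rho\circ\alpha_z^{-1}=\varepsilon_u$ with $u=wz^{-1}$, and $\gamma_z=\gamma_u^{-1}\gamma_w$. So \eqref{piece} holds on $\Pi$. Every trace on $B$ is the barycentre of a measure on $\Pi$, and both sides of \eqref{piece} respect barycentres, the left side by monotone convergence. This proves the claim.

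Set $Y=\bigoplus_{i,j}Y'_{ij}$. The formula for $X^*$ follows from \eqref{square} and \eqref{piece}. Condition b) holds because $B$ is simple. If a) failed, simplicity would make $\mathcal K(Y'_{00})$ unital. This is impossible, since it has the non-unital algebra $\mathcal K(Y_{00})$ as a tensor factor.
\end{proof}

\begin{lemma}\label{solve}
A state $\varphi\in T_\beta(B)$ satisfies $X^*\varphi\le\varphi$ if and only if $\varphi\in\iota_\beta(S'_\beta)$.
\end{lemma}

\begin{proof}
If $s\in S'_\beta$ then $g_\beta s=s$, and hence $X^*\iota_\beta(s)=\iota_\beta(s)$. Conversely, assume that $X^*\varphi\le\varphi$ and set $s=\kappa_\beta(\varphi)$. Evaluation at the unit gives $\int g_\beta\dd\mu_s\le1$. This forces $\mu_s=\delta_{t_\beta}$, so $s\in S'_\beta$ by Lemma \ref{bundle}. Then $X^*\varphi=\iota_\beta(s)$ is a state dominated by the state $\varphi$, and the two are equal.
\end{proof}

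Set $A'=\mathcal T_X\otimes\JS$, and let $\theta$ be its flow. By Lemma \ref{toeplitz} this algebra is unital, simple, nuclear and $\JS$-stable, and $A\subseteq A'$ is a $KK$-equivalence. By Lemma \ref{toeplitz} and Lemma \ref{solve} there is an affine homeomorphism $s\mapsto\phi_s$ from $S'_\beta$ onto $T_\beta(A')$, determined by $\phi_s|_B=\iota_\beta(s)$. For $\beta=0$ it is equivariant by \eqref{equiv}. The KMS states of $\theta$ are therefore exactly the states $\phi_s$ with $s\in S$. Such points $s$ are fixed by $\gamma$, so $\phi_s|_C=\iota(s)$. Hence $(\phi,\beta)\mapsto\kappa(\phi|_C)$ is a continuous, fibrewise affine bijection from the KMS bundle of $\theta$ onto $S$. It is thus an isomorphism of bundles.

It remains to identify $A'$. For $s\in S'_0=T(A)$ we have
\begin{equation}\label{restrict}
\phi_s|_A=\int\gamma_w^{-1}s\dd w .
\end{equation}
If $\gamma$ is trivial, $\theta$ fixes all traces, and \eqref{restrict} shows that the inclusion $A\subseteq A'$ is bijective on traces. Then $A\simeq A'$ by (C3), and Theorem \ref{main} follows.

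Assume instead that $A$ satisfies the UCT. Then so does $A'$. Since $\gamma$ is admissible, \eqref{restrict} shows that $\phi_s|_A$ and $s$ agree on $K_0(A)$. The isomorphism $K_*(A)\to K_*(A')$ induced by the inclusion is therefore compatible with the map $\phi_s\mapsto s$. By (C2) there is an isomorphism $\Phi:A\to A'$ with $\phi_s\circ\Phi=s$ for all $s\in T(A)$. The flow $\Phi^{-1}\circ\theta_t\circ\Phi$ has the properties in Theorem \ref{range}. Both theorems are now proved when $T(A)\ne\emptyset$.

\section{Proof of the main results when there is no trace}

Assume now that $T(A)=\emptyset$. Then $A$ is purely infinite by \cite{R}, and Theorem \ref{range} is a special case of Theorem \ref{main}. In the UCT class the result is Neagu's, \cite{N}. We reduce the general case to that of $\mathcal O_\infty$.

If $S=\emptyset$ the trivial flow will do. Otherwise $K=\pi(S)$ is a non-empty closed set which does not contain $0$. By Theorem 5.1 in \cite{EST} there is a system $O$, isomorphic to $\mathcal O_\infty$, such that $T_\beta(O)$ is a single point for $\beta\in K$ and empty for $\beta\notin K$. We identify $K_0(O)=\Z[1]$ with $\Z$.

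\begin{lemma}\label{negative}
For some finite-dimensional representation $V$ there is an invariant projection in $O\otimes\End V$ of class $-1$.
\end{lemma}

\begin{proof}
Since we can add copies of the unit, any negative class will do. Suppose that none occurs. Let $F_m$ be the fixed point algebra of $O\otimes\End(\chi_1\oplus\dots\oplus\chi_m)$, and let $e_{ij}$ be the matrix units. The map $K_0(F_m)\to K_0(O)=\Z$ is then positive, and after division by $m$ it is a state. Every state on $K_0$ of a unital exact $C^*$-algebra comes from a trace, by \cite{BlR} and \cite{H}. So there is $\tau_m\in T(F_m)$ with $\tau_m(1\otimes e_{jj})=1/m$ for all $j$. Define an invariant state on $O$ by $\varphi_m(a)=\tau_m(\int\alpha_z(a)\dd z\otimes1)$. If $a$ has degree $k$, the elements $a\otimes e_{j,j+k}$ lie in $F_m$, and hence
$$
|\varphi_m(aa^*)-\varphi_m(a^*a)|\le|k|\,\|a\|^2/m .
$$
By polarisation and invariance, a weak* limit point of $(\varphi_m)$ is a trace on $\mathcal O_\infty$. This is absurd.
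\end{proof}

Let $P_{-1}$ be such a projection, and set $P_1=1_O$ and $P_0=P_1\oplus P_{-1}$. Thus $P_k$ is a non-zero invariant projection of class $k$. The passage to residually finite-dimensional algebras in the next proof follows an idea of Dadarlat, \cite{D}.

\begin{lemma}\label{infinite}
There is a simple nuclear system $B$ which is $KK$-equivalent to $A$, such that $T_\beta(B)$ is a single point for $\beta\in K$ and empty for $\beta\notin K$. Every element of $K_0(B)$ is the class of a non-zero projection in a matrix algebra over the fixed point algebra of $B$.
\end{lemma}

\begin{proof}
The algebra $C_0(\R^2)\otimes A$ is $KK$-equivalent to $A$. It is quasidiagonal by \cite{V}, so it embeds in $\prod_mM_{k_m}/\bigoplus_mM_{k_m}$ for suitable integers $k_m$. Let $E_n$ be its inverse image in $\prod_{m\ge n}M_{k_m}$. Then $E_n$ is nuclear, $E_n=M_{k_n}\oplus E_{n+1}$, and the inductive limit along the projections $E_n\to E_{n+1}$ is $C_0(\R^2)\otimes A$. Let $E_n^+$ be $E_n$ with a unit adjoined, and let $\epsilon:E_n^+\to\C$ be the quotient map. Let $q_n:E_n^+\to E_{n+1}^+$ and $r_n:E_n^+\to M_{k_n}$ be the unital extensions of the two projections.

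For an integer $l_n$ to be chosen below, let $O_n$ be the corner defined by the invariant projection $P_1\oplus P_{-1}\oplus(P_0\otimes1_{k_n}\otimes1_{l_n})$. It is equivariantly Morita equivalent to $O$. Define a unital $*$-homomorphism $\psi_n$ from $E_n^+$ into the fixed point algebra of $E_{n+1}^+\otimes O_n$ by
$$
\psi_n(a)=(q_n(a)\otimes P_1)\oplus(\epsilon(a)1\otimes P_{-1})\oplus(1\otimes P_0\otimes r_n(a)\otimes1_{l_n}).
$$
Let $B$ be the limit of the systems $B_n=E_n^+\otimes O_{n-1}\otimes\dots\otimes O_1$ under the maps $\psi_n\otimes\id$.

A proper ideal in $B$ is determined by proper ideals $J_n\subseteq E_n^+$ with $\psi_n(J_n)\subseteq J_{n+1}\otimes O_n$. Then $\epsilon(J_n)=0$, $r_n(J_n)=0$ and $q_n(J_n)\subseteq J_{n+1}$ for all $n$. So all coordinates vanish on $J_n$, and $B$ is simple.

For $\beta\notin K$ the set $T_\beta(O_1)$ is empty, and hence so is $T_\beta(B)$. For $\beta\in K$ we have $T_\beta(B_n)\simeq T(E_n^+)\ne\emptyset$ by \eqref{product}. The connecting map is $\tau\mapsto c_n(\beta)\,\tau\circ q_n$ plus a term which does not depend on $\tau$. Here $c_n(\beta)$ is the value on $P_1$ of the state in $T_\beta(O_n)$. The unnormalised weights of the projections $P_k$ are continuous and strictly positive functions of $\beta\in K$. We can therefore choose $l_n$ so large that $c_n(\beta)\le1/2$ on $K\cap[-n,n]$. Then $T_\beta(B)$ is a single point for all $\beta\in K$.

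The map $a\mapsto a\otimes P_1\otimes\dots\otimes P_1$ is a $KK$-equivalence $E_n^+\to B_n$, and $E_n^+$ is $KK$-equivalent to $E_n\oplus\C$. The third summand of $\psi_n$ is zero in $KK$, since it factors through a map $M_{k_n}\to O_n$ which is zero on $K_0$. The class of the connecting map is therefore $[q_n]-[\epsilon(\cdot)1]$, which on $E_n\oplus\C$ is $[q_n|_{E_n}]\oplus0$. By Section 2.4 in \cite{MN}, the limit of a sequence of nuclear $C^*$-algebras is its homotopy colimit in the category $KK$, that is, the cone of $1-\text{shift}$ on the direct sum. The copies of $\C$ contribute the cone of an identity map, which is zero. Hence $B$ is $KK$-equivalent to $\varinjlim E_n$, and so to $A$.

Finally, for $n\geq 2$ the group $K_0(B_n)$ is generated by the classes of the invariant projections $e\otimes P_1\otimes\dots\otimes P_1$, where $e$ is a non-zero projection over $E_n^+$. Replacing one factor $P_1$ by $P_{-1}$ changes the sign of the class. Direct sums of these projections give all of $K_0(B_n)$.
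\end{proof}

Choose a non-zero invariant projection $e\in M_k(B)$ whose class corresponds to $[1_A]$ under a $KK$-equivalence, and set $B'=eM_k(B)e$. By Morita equivalence, $T_\beta(B')$ is a point for $\beta\in K$ and empty otherwise. In particular $B'$ has no trace, so $B'\otimes\JS$ is purely infinite. Two unital Kirchberg algebras are isomorphic when there is a $KK$-equivalence between them which preserves the class of the unit, by the Kirchberg--Phillips theorem, \cite{Ph}. Thus $B'\otimes\JS\simeq A$.

Add to $S$ an isolated point over $0$. By Section \ref{finite}, or by \cite{ES}, the resulting bundle is the KMS bundle of a $2\pi$-periodic flow on $\JS$. By \eqref{product} the product flow on $B'\otimes\JS$ has KMS bundle $(S,\pi)$. This completes the proof of Theorem \ref{main} and Theorem \ref{range}.

\section{Proof of Theorem \ref{counter}}

The group $\Gamma=SL_3(\Z)$ is exact and residually finite, and it has property (T). By \cite{CCG} it has a minimal subshift $\Omega$ which is an extension of a free odometer and carries more than one invariant probability measure. In particular the action on $\Omega$ is free. Hence
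$$
A=(C(\Omega)\rtimes_r\Gamma)\otimes\JS
$$
is unital, simple, exact and $\JS$-stable, and restriction to $C(\Omega)$ identifies $T(A)$ with the simplex of invariant probability measures. By a theorem of Glasner and Weiss, \cite{GW}, property (T) implies that the ergodic measures form a closed set.

Choose $\tau\in T(A)$ which is not extreme, and set $S=(T(A)\times\{0\})\cup(\{\tau\}\times\R)$. Suppose that a flow $\theta$ on $A$ has a KMS bundle isomorphic to $S$. Then $\theta$ has a unique $\beta$-KMS state $\phi_\beta$ for each $\beta\ne0$, and as $\beta\to0$ these states converge to a trace $\phi_0$ which is not extreme. By uniqueness $\phi_\beta$ generates a factor $M_\beta$; see Theorem 5.3.30 in \cite{BR}.

Let $\xi_\beta$ be the cyclic vector and $J_\beta$ the modular conjugation. For an analytic element $a$ we have $J_\beta a^*J_\beta\xi_\beta=\theta_{i\beta/2}(a)\xi_\beta$. Hence
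$$
\lim_{\beta\to0}\|a\xi_\beta-J_\beta a^*J_\beta\xi_\beta\|=0,
$$
first for analytic $a$ and then, by density, for all $a\in A$. Apply this to the canonical unitaries $u_g$, $g\in\Gamma$. It shows that the vectors $\xi_\beta$ are asymptotically invariant for the unitary representations $g\mapsto u_gJ_\beta u_gJ_\beta$. By property (T) there are, for small $\beta\ne0$, invariant unit vectors $\eta_\beta$ with $\|\eta_\beta-\xi_\beta\|\to0$.

The vector state of $\eta_\beta$ on $M_\beta$ is invariant under conjugation by the unitaries $u_g$, so it defines an invariant measure $\nu_\beta$ on $\Omega$. The spectral projection in $M_\beta$ of an invariant Borel subset of $\Omega$ commutes with $C(\Omega)$, with all $u_g$ and with $\JS$. Since $M_\beta$ is a factor, it is $0$ or $1$. Thus $\nu_\beta$ is ergodic. But $\nu_\beta$ converges to the measure of $\phi_0$, which is therefore ergodic. So $\phi_0$ is extreme, and this contradiction proves Theorem \ref{counter}.

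\end{document}
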